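\documentclass[twoside,english]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}

\begin{document}

\title{The countable groups that admit a ratio ergodic theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a countable group has a sequence of finite sets along which the ratio ergodic theorem holds for all ergodic non-singular actions if and only if its finitely generated subgroups have polynomial growth of uniformly bounded degree. In particular, a finitely generated group has such a sequence exactly when it is virtually nilpotent. The positive direction rests on a non-homogeneous metric with the Besicovitch property, which we construct on every simply connected nilpotent Lie group, and on a second moment proof of a Chacon-Ornstein type lemma. The negative direction makes no assumption on the averaging sets, and uses branching random walks and the structure of approximate groups.
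\end{abstract}

\maketitle

\section{Introduction}

Let a countable group $G$ act by non-singular maps $\omega\mapsto g\omega$ on a standard $\sigma$-finite measure space $(\Omega,\mu)$. Define $w_g$ by $\mu(gA)=\int_A w_g\,d\mu$, and for $f\in L^1$ put
\[
\widehat T^gf(\omega)=f(g\omega)w_g(\omega).
\]
These operators preserve integrals. The chain rule $w_{ab}(\omega)=w_a(b\omega)w_b(\omega)$ gives $\widehat T^b\widehat T^a=\widehat T^{ab}$. Given non-empty finite sets $F_n\subseteq G$, write
\[
S_nf=\sum_{g\in F_n}\widehat T^gf,\qquad R_n(f,h)=\frac{S_nf}{S_nh}.
\]
We call $(F_n)$ \emph{good} for an ergodic action if, for all $f,h\in L^1$ with $\int h\neq0$, at almost every point $R_n(f,h)$ is defined for large $n$ and tends to $\int f/\int h$.

\subsection{The ratio ergodic theorem}

The classical theorems of Hopf and Hurewicz provide good sequences in $\mathbb Z$. Following a partial result of Feldman \cite{F07}, Hochman \cite{H10} proved that the balls of any norm are good for all free ergodic non-singular actions of $\mathbb Z^d$. Dooley and Jarrett \cite{DJ} extended this to rectangles. Jarrett \cite{J} found a good sequence in the discrete Heisenberg groups, using a metric for which Le Donne and Rigot \cite{LR1} had proved the Besicovitch covering property.

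In the other direction, Hochman \cite{H13} showed that no sequence works in $\bigoplus_{n=1}^\infty\mathbb Z$, and that no sequence of standard word balls works in the Heisenberg group or in a non-abelian free group. For general groups of polynomial growth he obtained convergence only in density. There are also theorems in which the averaging sets are random, such as that of Bowen and Nevo \cite{BN} for free groups. The question of which groups possess a single sequence that is good for all actions is raised in \cite{J}, where $\mathbb Q^d$ and abelian groups of finite rank are singled out as open cases. We answer it in full.

\begin{thm}\label{thm:main}
For a countably infinite group $G$ the following are equivalent.
\begin{enumerate}
\item\label{it:growth} There is a $d$ such that every finitely generated subgroup of $G$ has polynomial growth of degree at most $d$.
\item\label{it:all} There are finite sets $F_1\subseteq F_2\subseteq\ldots$ with union $G$ which form a good sequence for every ergodic non-singular action of $G$.
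\item\label{it:some} Some sequence of non-empty finite subsets of $G$ is good for every free, ergodic, measure-preserving action on a non-atomic standard $\sigma$-finite measure space.
\end{enumerate}
\end{thm}

By Gromov's theorem \cite{G81}, a finitely generated group therefore admits a ratio ergodic theorem if and only if it is virtually nilpotent. A countable abelian group admits one if and only if its torsion-free rank is finite. Every sequence fails in the lamplighter groups, in groups of intermediate growth, and in all non-amenable groups.

The good sets are explicit. Let $N$ be a connected, simply connected nilpotent Lie group of step at most $s$, where $s\geq1$, and identify it with its Lie algebra $\mathfrak n$ by the exponential map. Let $\mathfrak n=\mathfrak n^1\supseteq\mathfrak n^2\supseteq\ldots$ be the lower central series. Choose complements $\mathfrak n^k=V_k\oplus\mathfrak n^{k+1}$, give each $V_k$ an arbitrary norm, and let $x_k\in V_k$ be the components of $x$. For a sufficiently large constant $\Lambda$, specified in section \ref{sec:gauge}, define
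\begin{equation}\label{eq:gauge}
\Psi(t)=\Lambda t(1+t)^s,\qquad \Phi_0=0,\qquad
\Phi_k(x)=\|x_k\|+\Psi(\Phi_{k-1}(x)),
\end{equation}
and put $\Phi=\Phi_s$.

\begin{thm}\label{thm:balls}
Let $\rho:\Gamma\to N$ be a homomorphism from a countable group, let $\Gamma_1\subseteq\Gamma_2\subseteq\ldots$ be subgroups with union $\Gamma$, and let $0<r_1\leq r_2\leq\ldots$ tend to infinity. Suppose that the sets
\[
B_n=\{g\in\Gamma_n\,:\,\Phi(\rho(g))\leq r_n\}
\]
are finite. Then for every non-singular action of $\Gamma$ on a probability space and every $f\in L^1$, the ratios over $B_n$ satisfy
\[
R_n(f,1)\longrightarrow\mathbb E(f\,|\,\mathcal I)\qquad\text{almost everywhere},
\]
where $\mathcal I$ is the $\sigma$-algebra of invariant sets. In particular, $(B_n)$ is good for every ergodic non-singular action.
\end{thm}

For $\Gamma_n=\mathbb Z^d\subseteq\mathbb R^d$ and $s=1$ the function $\Phi$ is an arbitrary norm, and we recover the main theorem of \cite{H10}. For $\mathbb Q^d$ one can take $B_n=\{u\in\frac1{n!}\mathbb Z^d:\|u\|\leq n\}$.

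\subsection{The Chacon-Ornstein lemma}

As in \cite{H10}, we combine convergence on coboundaries with a maximal inequality. The former requires a statement in the spirit of the Chacon-Ornstein lemma. For $\sigma\in\Gamma$ and $B\subseteq\Gamma$ write $\partial_\sigma B=\{g\in B:\sigma g\notin B\}$.

\begin{thm}\label{thm:boundary}
In the setting of theorem \ref{thm:balls}, for each $\sigma\in\Gamma$,
\[
\frac{\sum_{g\in\partial_\sigma B_n}w_g}{\sum_{g\in B_n}w_g}\longrightarrow0\qquad\text{almost everywhere}.
\]
\end{thm}

The corresponding results in \cite{H10,DJ,J} are proved by repeatedly covering with thickened spheres. Our argument shares with them the use of many widely separated scales and of an induction on a notion of dimension, but the coverings are replaced by an $L^2$ estimate. Heavy boundaries would produce arbitrarily many non-negative functions which are almost orthogonal and have integrals bounded below.

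\subsection{The Besicovitch property}

A metric space has the \emph{Besicovitch property} if there is a $C$ such that every finite family of balls has a subfamily which covers all the centers and covers no point more than $C$ times. Its use in ratio maximal inequalities goes back to Becker \cite{B83}. Le Donne and Rigot \cite{LR2} proved that a stratified group carries a \emph{homogeneous} metric with this property only when its step is at most two. This obstruction disappears when homogeneity is dropped.

\begin{thm}\label{thm:metric}
For some $\gamma>0$, the formula $\Phi(xy^{-1})^\gamma$ defines a proper right-invariant metric on $N$ which induces its topology and has the Besicovitch property.
\end{thm}

For sequences satisfying an almost centrality condition, Hochman \cite{H13} deduced a form of the Besicovitch property from the ratio theorem. In theorem \ref{thm:main} the sets are arbitrary, and we extract different information: $G$ must be amenable, and the $F_n$ must have nearly maximal multiplicative energy. This brings in the theorem of Breuillard, Green and Tao \cite{BGT}.

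Sections \ref{sec:nonamenable} and \ref{sec:amenable} prove that (\ref{it:some}) implies (\ref{it:growth}) in theorem \ref{thm:main}. Section \ref{sec:gauge} develops the geometry of $\Phi$ and proves theorem \ref{thm:metric}, and section \ref{sec:boundary} proves theorem \ref{thm:boundary}. The proofs of theorems \ref{thm:balls} and \ref{thm:main} are finished in section \ref{sec:ratio}.

\section{Branching random walks and non-amenable groups}\label{sec:nonamenable}

In a non-amenable group one action defeats every sequence. We build it from a transient tree-indexed random walk (see \cite{BP} for such walks), as the Mackey range of a cocycle.

\begin{prop}\label{prop:nonamenable}
A countable non-amenable group $G$ has a free, ergodic, measure-preserving action on a non-atomic standard $\sigma$-finite space for which no sequence is good.
\end{prop}

\begin{proof}
By Kesten's criterion \cite{K59}, some symmetric probability measure on $G$ acts on $\ell^2(G)$ with norm less than $1$. Let $\lambda$ be a convolution power of it with norm at most $1/4$.

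\smallskip\noindent\textbf{The action.}
Let $\mathbb F$ be the free group on $a,b$. Let $Y=(G^3\times[0,1])^{\mathbb F}$, with independent coordinates $y(v)=(\alpha_v,\beta_v,\gamma_v,t_v)$ of law $\lambda\times\lambda\times\lambda\times\mathrm{Leb}$, and with the ergodic shift $(uy)(v)=y(vu)$. The rules
\[
Z_e=e,\qquad Z_{av}=\alpha_vZ_v,\qquad Z_{bv}=\beta_vZ_v\qquad(v\in\mathbb F)
\]
define a $G$-valued random walk indexed by the $4$-regular tree, and $Z_{vu}(y)=Z_v(uy)Z_u(y)$. Since $\lambda$ is symmetric, the increments read away from the root are independent with law $\lambda$. For each $g\in G$,
\begin{equation}\label{eq:transient}
\sum_v\mathbb P(Z_v=g)\leq1+\sum_{k\geq1}4\cdot3^{k-1}4^{-k}<\infty.
\end{equation}

On $Y\times G$, with counting measure on $G$, there are commuting measure-preserving actions
\[
u(y,g)=(uy,Z_u(y)g)\quad(u\in\mathbb F),\qquad
\sigma(y,g)=(y,g\sigma^{-1})\quad(\sigma\in G).
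\]
By (\ref{eq:transient}), almost every $\mathbb F$-orbit meets each $Y\times\{g\}$ in a finite set, and almost surely the $t_v$ are distinct. So $\mathbb F$ acts freely and has a measurable fundamental domain: enumerate $G$, and among the points of an orbit with earliest $G$-coordinate choose the one with smallest $t_e$.

Let $\Omega=(Y\times G)/\mathbb F$, with the measure of this domain. It is non-atomic, and $G$ acts on it preserving the measure. This action is free because $\mathbb F$ acts freely on $Y$. It is ergodic because subsets of $Y\times G$ invariant under both groups correspond to $\mathbb F$-invariant subsets of $Y$.

\smallskip\noindent\textbf{Three functions.}
Summing over $\mathbb F$-orbits the indicators of
\[
\{g=e\},\qquad\{\gamma_eg=e\},\qquad\{g=e,\ t_e\leq1/\sqrt2\}
\]
gives integer-valued functions $f_1,f_2,f_3$ on $\Omega$ with integrals $1,1,1/\sqrt2$. At the image of $(y,e)$, the sums $S_nf_1$ and $S_nf_2$ equal
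\[
U_n=\#\{v:Z_v\in F_n\},\qquad V_n=\#\{v:\gamma_vZ_v\in F_n\}.
\]
Suppose $(F_n)$ is good. Then $V_n/U_n\to1$ for almost every $y$. Also $U_n\to\infty$, since the fractions $S_nf_3/U_n$ have an irrational limit (this device is from \cite{H13}). Hence
\begin{equation}\label{eq:blowup}
2^{V_n}(2/3)^{U_n}\to\infty\qquad\text{almost surely}.
\end{equation}

\smallskip\noindent\textbf{A supermartingale.}
Fix $n$. For $v\in\mathbb F$ let $i_v$ be the indicator of $\gamma_vZ_v\in F_n$, and let $j_v$ be the number of children $v'$ of $v$ with $Z_{v'}\in F_n$. Condition on all $Z_v$ with $|v|\leq k$ and all $\gamma_v$ with $|v|<k$. The variables $2^{i_v}(2/3)^{j_v}$, $|v|=k$, are then independent. Each $v$ has at least three children, so with $p=\lambda(F_nZ_v^{-1})$ the conditional mean is at most
\[
(1+p)(1-p/3)^3\leq1.
\]
Thus $\prod_{|v|\leq k}2^{i_v}(2/3)^{j_v}$ has mean at most $1$ for every $k$. By Fatou's lemma, $\mathbb E(2^{V_n}(2/3)^{U_n})\leq1$. Another application of Fatou's lemma contradicts (\ref{eq:blowup}).
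\end{proof}

\section{Multiplicative energy and amenable groups}\label{sec:amenable}

In this section $G$ is infinite and amenable. Let $(X,m)$ be the Bernoulli shift $([0,1]^2)^G$, with product Lebesgue measure and action $(gx)(u)=x(ug)$. It is free and mixing. Its finite powers are isomorphic to it, and we denote their measures by $m$ as well. A set $A$ of positive measure is \emph{$(K,\varepsilon)$-invariant} if $m(A\setminus g^{-1}A)\leq\varepsilon m(A)$ for all $g\in K$.

We first give a criterion for failure. Like the constructions in \cite{H10,H13}, it sums functions of small integral, each of which makes the ratios large at some scale. The space will be a restricted product of the kind used in \cite{D}.

\begin{lem}\label{lem:criterion}
Suppose that for every finite $K\subseteq G$, every $0<\varepsilon<1$ and every $n_0$ there are a $(K,\varepsilon)$-invariant set $A\subseteq X$ and a function $\varphi\geq0$ with $\int\varphi\,dm\leq\varepsilon m(A)$, such that
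\[
m\{x\in A:S_n\varphi(x)\geq S_n1_A(x)\text{ for some }n\geq n_0\}\geq\tfrac12m(A).
\]
Then $(F_n)$ does not satisfy condition (\ref{it:some}) of theorem \ref{thm:main}.
\end{lem}

\begin{proof}
For each $l$ fix a sequence $\mathcal U_l$ of positive measure subsets of $X^l$ which is dense in the measure algebra. We choose non-empty finite sets $K_1\subseteq K_2\subseteq\ldots$ exhausting $G$ recursively. Given $K_k$, take $A_k,\varphi_k$ from the hypothesis with $K=K_k$, $n_0=k$ and
\[
\varepsilon_k=2^{-k}|K_k|^{-1}\prod_{j<k}m(A_j).
\]
Choose a finite set $I_k$ of integers $n\geq k$ so that
\[
A_k'=\{x\in A_k:S_n\varphi_k(x)\geq S_n1_{A_k}(x)\text{ for some }n\in I_k\}
\]
has measure at least $m(A_k)/4$. For $U\subseteq X^l$ and $l\leq k$ write $U^{(k)}=U\times A_{l+1}\times\ldots\times A_k$. By the mean ergodic theorem on $X^k$ there is a finite $W_k\subseteq G$ with
\begin{equation}\label{eq:mean}
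\Big\|\frac1{|W_k|}\sum_{g\in W_k}\frac{1_{gU^{(k)}}}{m(U^{(k)})}-1\Big\|_1<\frac1k
\end{equation}
for the first $k$ members $U$ of each of $\mathcal U_1,\ldots,\mathcal U_k$. We require $K_{k+1}$ to contain $W_k$ and all $F_n$ with $n\in I_k$.

\smallskip\noindent\textbf{The action.}
Let $\tau_k=\prod_{j>k}m(\,\cdot\,|A_j)$. Give $\Omega_k=X^k\times\prod_{j>k}A_j$ the measure
\[
\Big(\prod_{j\leq k}m(A_j)\Big)^{-1}\,m\times\tau_k.
\]
These measures are consistent and define a $\sigma$-finite measure $\mu$ on $\Omega=\bigcup_{k\geq0}\Omega_k$. As $\sum|K_j|\varepsilon_j<\infty$, the Borel-Cantelli lemma shows that for almost every $\omega$,
\begin{equation}\label{eq:stay}
K_j\omega_j\subseteq A_j\qquad\text{for all large }j.
\end{equation}
So the diagonal action is defined on a conull subset of $\Omega$. An element $g$ maps $X^k\times\prod_{j>k}(A_j\cap g^{-1}A_j)$ onto $X^k\times\prod_{j>k}(A_j\cap gA_j)$ preserving $\mu$, and these sets increase to conull sets. Hence $\mu$ is invariant. The first coordinate shows that the action is free and the space non-atomic.

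\smallskip\noindent\textbf{Ergodicity.}
Let $B$ be invariant, and for $x\in X^k$ put $b_k(x)=\tau_k\{\omega':(x,\omega')\in B\}$. For $g\in K_{k+1}$ the two infinite products just considered have $\tau_k$-measure at least $1-2^{-k}$, so $|b_k(gx)-b_k(x)|\leq2^{-k}$ almost everywhere. The mean of $b_l$ on $U\in\mathcal U_l$ equals the mean of $b_k$ on $U^{(k)}$. By (\ref{eq:mean}), for large $k$ this is within $2^{-k}+1/k$ of $\int b_k\,dm$. It is therefore independent of $l$ and $U$, and all the $b_l$ equal the same constant. Martingale convergence on each $\Omega_l$ shows that $1_B$ is constant.

\smallskip\noindent\textbf{Divergence.}
Let $h=1_{\Omega_0}$ and $f(\omega)=\sum_{k\geq1}k\varphi_k(\omega_k)1_{\Omega_k}(\omega)$. Then $\int h=1$ and $\int f\leq\sum k2^{-k}$. By independence, almost every $\omega\in\Omega_0$ has $\omega_k\in A_k'$ for infinitely many $k$. For large such $k$, (\ref{eq:stay}) gives $F_n\omega\subseteq\Omega_k$ for all $n\in I_k$. So for some $n\in I_k$,
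\[
S_nf(\omega)\geq kS_n\varphi_k(\omega_k)\geq kS_n1_{A_k}(\omega_k)\geq kS_nh(\omega).
\]
Thus $R_n(f,h)(\omega)$ has no finite limit.
\end{proof}

The almost invariant sets come from the next lemma. It is essential that $D$ and $c$ do not depend on $F$.

\begin{lem}\label{lem:sets}
Let $K\subseteq G$ be finite and $0<\varepsilon,\eta<1$. There are a finite $D\subseteq G$ and $c>0$ such that for every non-empty finite $F\subseteq G$ there exist $A\subseteq X$ and $\zeta\geq0$ with $\int\zeta\,dm=1$ and the following properties.
\begin{enumerate}
\item $A$ is $(K,\varepsilon)$-invariant and $c\leq m(A)\leq\eta$.
\item $\sum_{a\in F}\zeta(ax)\geq|F|/\eta$ for all $x\in A$.
\item If $g\notin D^{-1}D$, then $m(A\cap g^{-1}A)\leq m(A)^2+|FD\cap FDg|/|F|$.
\item If $g\notin D^{-1}F^{-1}FD$, then $A$ and $g^{-1}A$ are independent.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a non-empty finite $W$ with $|gW\setminus W|\leq\varepsilon|W|/2$ for $g\in K$. Put $\theta=1/(2|W|)$ and $D=WW^{-1}\cup W^{-1}$. Given $x\in X$, call $u\in G$ \emph{occupied} if the first coordinate of $x(u)$ is at most $\eta/|F|$, and \emph{marked} if the second is at most $\theta$. Let $\zeta$ equal $|F|/\eta$ when $e$ is occupied, and $0$ otherwise. The event $V$ that $F$ contains an occupied point satisfies $\eta/2\leq m(V)\leq\eta$. Define
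\[
C=\{e\text{ is marked}\}\cap\bigcap_{p\in W}p^{-1}V,\qquad A=\bigcup_{p\in W}pC.
\]
Then $A\subseteq V$, which gives (2) and $m(A)\leq\eta$. Increasing events in independent variables are positively correlated (Harris' inequality), so $m(A)\geq m(C)\geq c:=\theta(\eta/2)^{|W|}$.

For $p\neq q$ the event $qC$ requires $q^{-1}$ to be marked, and this is independent of $pC$. Hence $m(pC\cap qC)\leq\theta m(C)$, and inclusion-exclusion gives $m(A)\geq|W|m(C)/2$. For $g\in K$ we obtain
\[
m(gA\setminus A)\leq|gW\setminus W|\,m(C)\leq\varepsilon m(A),
\]
which proves (1).

The event $A$ depends only on the occupied points of $FD$ and the marked points of $D$, while $g^{-1}A$ depends on those of $FDg$ and $Dg$. This gives (4). In (3) the sets $D$ and $Dg$ are disjoint. Conditioned on $FD\cap FDg$ being unoccupied, the two events are independent, and by monotonicity each has probability at most $m(A)$. The conditioning event fails with probability at most $|FD\cap FDg|/|F|$.
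\end{proof}

For the rest of this section, assume that $(F_n)$ satisfies condition (\ref{it:some}) of theorem \ref{thm:main}. The normalized multiplicative energy of a finite set is
\[
\mathcal E(F)=|F|^{-3}\sum_{g\in G}|F\cap Fg|^2.
\]
The term $g=e$ shows that $\mathcal E(F)\geq1/|F|$.

\begin{prop}\label{prop:energy}
$\liminf_n\mathcal E(F_n)>0$.
\end{prop}

\begin{proof}
Suppose not, and let $K,\varepsilon,n_0$ be given. Apply lemma \ref{lem:sets} with $\eta=\varepsilon/4$ to $F=F_n$. By Cauchy-Schwarz,
\[
\sum_{a\in F}|FD\cap FDa|\leq\sum_{p,q\in D}\sum_{a\in F}|F\cap Fqap^{-1}|\leq|D|^2|F|^2\mathcal E(F)^{1/2}.
\]
Therefore
\[
\frac1{|F|}\int_AS_n1_A\,dm\leq m(A)^2+\frac{|D|^2}{|F|}+|D|^2\mathcal E(F)^{1/2}.
\]
Since $m(A)\geq c$, we can choose $n\geq n_0$ for which the right side is at most $2m(A)^2$. Then $S_n1_A\leq4|F|m(A)$ on at least half of $A$. The function $\varphi=\varepsilon m(A)\zeta$ has $S_n\varphi\geq4|F|m(A)$ on $A$, so lemma \ref{lem:criterion} gives a contradiction.
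\end{proof}

Large energy will place a fixed fraction of $F_n$ in a coset of a virtually nilpotent subgroup. This subgroup varies with $n$, and we have to show that its limit is large. We start with a fixed subgroup. Write $M_n=S_n/|F_n|$, and let $\pi_n$ be the distribution of $ab^{-1}$ for independent uniform $a,b\in F_n$.

\begin{lem}\label{lem:cosets}
If $H\leq G$ has infinite index, then $\pi_n(pHq)\to0$ for all $p,q\in G$. In particular $\pi_n(E)\to0$ for finite $E$.
\end{lem}

\begin{proof}
The action $(gz)(Ht)=z(Htg)$ on $\{\pm1\}^{H\backslash G}$, with independent uniform coordinates, is weakly mixing because $H\backslash G$ is infinite. Its product with $X$ is free, ergodic and non-atomic. For $f(z)=z(Hp^{-1})$ we get $M_nf\to0$ almost everywhere, so by bounded convergence
\[
\sum_{Ht\in H\backslash G}\Big(\frac{|p^{-1}F_n\cap Ht|}{|F_n|}\Big)^2=\|M_nf\|_2^2\to0.
\]
The claim follows since $ab^{-1}\in pHq$ means $p^{-1}a\in Hqb$.
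\end{proof}

\begin{prop}\label{prop:index}
Let $L_n$ be subgroups of $G$ whose indicator functions converge pointwise to that of $L$. If $|F_n\cap y_nL_n|\geq\delta|F_n|$ for some $\delta>0$ and $y_n\in G$, then $L$ has finite index.
\end{prop}

\begin{proof}
Suppose the index is infinite. Given $K,\varepsilon,n_0$, we verify the hypothesis of lemma \ref{lem:criterion}. Fix an integer $J\geq8/\varepsilon$ and put $\eta=\delta/(4J^2)$. Apply lemma \ref{lem:sets}, with parameters $K,\varepsilon/2,\eta$, to each of the sets $F_n'=F_n\cap y_nL_n$. We obtain $D,c$ and $A_n,\zeta_n$. After passing to a subsequence, $\alpha\leq m(A_n)\leq2\alpha$ for some $\alpha>0$. The events $A_n$ and $g^{-1}A_n$ are independent unless $g$ lies in the finite set
\[
E_n=D^{-1}(F_n')^{-1}F_n'D\subseteq D^{-1}L_nD.
\]

\smallskip\noindent\textbf{Choosing the scales.}
Let $\tau=c^{J+1}/J$. We select $n_0\leq n_1<\ldots<n_J$ with
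\begin{equation}\label{eq:scales}
\pi_{n_j}(E_{n_i})\leq\tau\qquad(i\neq j).
\end{equation}
To do this, take each $n_j$ so large that $\pi_{n_j}(D^{-1}LD)\leq\tau$ and, for all $i<j$,
\[
\pi_{n_j}(E_{n_i})\leq\tau,\qquad E_{n_j}\cap F_{n_i}F_{n_i}^{-1}\subseteq D^{-1}LD.
\]
The inequalities are supplied by lemma \ref{lem:cosets}, and the inclusion by the convergence $L_n\to L$.

\smallskip\noindent\textbf{The set.}
On $X^J$ let $C_j=\{x:x_j\in A_{n_j}\}$ and $A=\bigcup_jC_j$. The $C_j$ are independent and $\sum m(C_j)\leq J\eta\leq1$, so
\begin{equation}\label{eq:union}
m(A)\geq\tfrac12\sum_jm(C_j)\geq\tfrac12J\alpha.
\end{equation}
It follows that $A$ is $(K,\varepsilon)$-invariant.

\smallskip\noindent\textbf{One function for all the scales.}
Let $u_j=1_{C_j}/m(C_j)$ and $u=\prod_ju_j$, so that $\int u=1$. We claim that at scale $n_j$ the function $u$ can stand in for $u_j$. The correlation $\kappa_i(g)=\int u_i(x)u_i(gx)\,dm$ lies in $[0,1/c]$ and equals $1$ outside $E_{n_i}$. By independence of the coordinates and (\ref{eq:scales}),
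\[
\|M_{n_j}(u-u_j)\|_2^2=\sum_g\pi_{n_j}(g)\,\kappa_j(g)\Big(\prod_{i\neq j}\kappa_i(g)-1\Big)\leq J\tau c^{-J}=c.
\]
As $m(C_j)\geq c$, the mean of $|M_{n_j}(u-u_j)|$ on $C_j$ is at most $1$. For $i\neq j$ the mean of $M_{n_j}u_i$ on $C_j$ is $1$, by independence. Hence
\[
\Delta_j=|M_{n_j}(u-u_j)|+\sum_{i\neq j}M_{n_j}u_i
\]
exceeds $4J$ on at most a quarter of $C_j$. By (\ref{eq:union}), these exceptional sets together fill at most half of $A$.

Finally, let
\[
\varphi(x)=2\alpha\Big(u(x)+\frac1J\sum_j\zeta_{n_j}(x_j)\Big).
\]
Then $\int\varphi=4\alpha\leq\varepsilon m(A)$. On $A_{n_j}$ we have $M_{n_j}\zeta_{n_j}\geq\delta/\eta=4J^2$. Since $1_A\leq2\alpha\sum_iu_i$, at every non-exceptional point of $C_j$ we get
\[
M_{n_j}1_A\leq2\alpha(M_{n_j}u+\Delta_j)\leq2\alpha(M_{n_j}u+4J)\leq M_{n_j}\varphi.
\]
Lemma \ref{lem:criterion} now gives a contradiction.
\end{proof}

A \emph{$K$-approximate group}, for a number $K\geq1$, is a finite symmetric set $H\ni e$ such that $H^2$ is covered by $K$ left translates of $H$. We use the following two results, which hold in any ambient group.

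\begin{thm*}[{Tao \cite[\S5]{T08}}]
For each $\kappa>0$ there is a $K$ such that, if $\mathcal E(F)\geq\kappa$, then $|F\cap xH|\geq|F|/K$ for some element $x$ and some $K$-approximate group $H$.
\end{thm*}

\begin{thm*}[{Breuillard, Green and Tao \cite[Theorem 1.6]{BGT}}]
For each $K$ there is an $\ell$ such that every $K$-approximate group is covered by $\ell$ left cosets of a subgroup whose quotient by some finite normal subgroup is nilpotent of step at most $\ell$ and generated by at most $\ell$ elements.
\end{thm*}

\begin{cor}\label{cor:growth}
$G$ satisfies condition (\ref{it:growth}) of theorem \ref{thm:main}.
\end{cor}

\begin{proof}
By proposition \ref{prop:energy} and these theorems, there are $\delta>0$, $d$, and cosets $y_nL_n$ with $|F_n\cap y_nL_n|\geq\delta|F_n|$, where each $L_n$ is finitely generated of polynomial growth of degree at most $d$. Pass to a subsequence along which $L_n$ converges pointwise to a subgroup $L$. By proposition \ref{prop:index}, $L$ has finite index. If $H\leq G$ is finitely generated, then so is its finite index subgroup $H\cap L$, which therefore lies in some $L_n$. So $H$ has growth of degree at most $d$.
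\end{proof}

\section{The Besicovitch property in nilpotent Lie groups}\label{sec:gauge}

We turn to the positive results, with $N$ and $V_k$ as in the introduction. We have $x^{-1}=-x$, and the Baker-Campbell-Hausdorff formula gives
\[
(xy)_k=x_k+y_k+P_k(x,y).
\]
Here $P_k$ is a polynomial of degree at most $s$ in the components of index less than $k$, and each of its monomials involves both $x$ and $y$. So there is a $C_0\geq1$ such that, if $a\geq b$ are the numbers $\sum_{j<k}\|x_j\|$ and $\sum_{j<k}\|y_j\|$ in decreasing order, then
\begin{equation}\label{eq:BCH}
\|P_k(x,y)\|\leq C_0\,b(1+a)^s.
\end{equation}

Fix $\varepsilon=1/(8s)$ and any $\Lambda\geq8C_0/\varepsilon$, and define $\Psi$ and $\Phi_k$ by (\ref{eq:gauge}). The $\Phi_k$ are continuous, and
\[
\Phi_k(x^{-1})=\Phi_k(x),\qquad\Phi_{k-1}\leq\Phi_k,\qquad\sum_{j\leq k}\|x_j\|\leq\Phi_k(x).
\]
In particular (\ref{eq:BCH}) remains true when $a\geq b$ are $\Phi_{k-1}(x)$ and $\Phi_{k-1}(y)$ in decreasing order.

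Give $V_k\oplus\mathbb R$ the norm $\|(v,t)\|=\|v\|+|t|$. Then $\Phi_k(x)$ is the norm of
\[
\xi_k(x)=\big(x_k,\Psi(\Phi_{k-1}(x))\big).
\]
Partition $V_k\oplus\mathbb R$ into $\{0\}$ and finitely many cones, each meeting the unit sphere in a set of diameter at most $\varepsilon$. The \emph{color} of $x$ is the list of cells containing $\xi_1(x),\ldots,\xi_s(x)$. Let $\chi$ be the number of colors. If $\xi,\xi'$ lie in one cell and $\|\xi'\|\leq\|\xi\|$, comparing $\xi'$ with the positive multiple of $\xi$ of the same length gives
\begin{equation}\label{eq:cone}
\|\xi-\xi'\|\leq\|\xi\|-(1-\varepsilon)\|\xi'\|.
\end{equation}

The point of $\Psi$ is that a gain in $\Phi_{k-1}$ is magnified enough to pay for the commutator terms in the next layer.

\begin{lem}\label{lem:step}
Let $x,y$ have the same color, with $\Phi_k(y)\leq\Phi_k(x)$, and let $a\geq b$ be $\Phi_{k-1}(x),\Phi_{k-1}(y)$ in decreasing order. Suppose that $z\in N$ and $\frac14\leq c\leq1$ satisfy
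\[
\Phi_{k-1}(z)\leq a-cb,\qquad\|z_k-(x_k-y_k)\|\leq2C_0\,b(1+a)^s.
\]
Then $\Phi_k(z)\leq\Phi_k(x)-(c-2\varepsilon)\Phi_k(y)$.
\end{lem}

\begin{proof}
Let $\Delta=\Psi(a)-\Psi(a-cb)$. Since $\Psi$ is convex and $\Psi(0)=0$,
\[
\Delta\geq\Psi(b)-\Psi(b-cb)\geq c\Psi(b).
\]
From the formula for $\Psi$ we also have $\Delta\geq c\Lambda b(1+a)^s$, so $2C_0b(1+a)^s\leq\varepsilon\Delta$. Thus
\begin{align*}
\Phi_k(z)&\leq\|x_k-y_k\|+\Psi(a)-(1-\varepsilon)\Delta\\
&\leq\|x_k-y_k\|+\Psi(a)-(c-\varepsilon)\Psi(b)\\
&=\|\xi_k(x)-\xi_k(y)\|+(1-c+\varepsilon)\Psi(b).
\end{align*}
Now use (\ref{eq:cone}) and $\Psi(b)\leq\Phi_k(y)$.
\end{proof}

\begin{prop}\label{prop:conical}
If $x,y$ have the same color and $\Phi_k(y)\leq\Phi_k(x)$, then
\[
\Phi_k(x^{-1}y)=\Phi_k(y^{-1}x)\leq\Phi_k(x)-\tfrac34\Phi_k(y).
\]
\end{prop}

\begin{proof}
We prove this by induction with $1-2k\varepsilon\geq\frac34$ in place of $\frac34$. The case $k=0$ is trivial. For the inductive step apply lemma \ref{lem:step} to $z=y^{-1}x$ with $c=1-2(k-1)\varepsilon$. Its first hypothesis is the inductive assumption, whichever of $\Phi_{k-1}(x),\Phi_{k-1}(y)$ is larger. Its second follows from (\ref{eq:BCH}).
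\end{proof}

Consequently each set $B=\{\Phi\leq r\}$ or $B=\{\Phi<r\}$ has the property
\begin{equation}\label{eq:closed}
x,y\in B\text{ of the same color}\quad\Longrightarrow\quad y^{-1}x\in B.
\end{equation}
So does each set $B_n$ of theorem \ref{thm:balls}, when $\Gamma$ is colored through $\rho$.

\begin{lem}\label{lem:cover}
Consider a group colored with $\chi$ colors, and a nested family of subsets which contain $e$ and satisfy (\ref{eq:closed}). Suppose a member $B(u)$ of the family is given for each $u$ in a finite set $U$. Then some of the sets $B(u)u$ cover $U$ with multiplicity at most $\chi$.
\end{lem}

\begin{proof}
Go through $U$ in decreasing order of $B(u)$, keeping $B(u)u$ when $u$ is not yet covered. Suppose a point $g$ lies in more than $\chi$ of the retained sets. Then $g=xu=yv$, where $u$ was retained before $v$, and $x\in B(u)$ and $y\in B(v)\subseteq B(u)$ have the same color. But then $v=y^{-1}xu\in B(u)u$ was already covered.
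\end{proof}

\begin{proof}[Proof of theorem \ref{thm:metric}]
The function $\Phi$ is continuous, proper, symmetric and vanishes only at $e$. In view of lemma \ref{lem:cover}, it remains to make $\Phi^\gamma$ subadditive. We show by induction on $k$ that for some $C\geq1$ and $0<\theta\leq1$,
\begin{equation}\label{eq:holder}
\Phi_k(xy)\leq A+CA^{1-\theta}B^\theta,
\end{equation}
where $A\geq B$ are $\Phi_k(x),\Phi_k(y)$ in decreasing order.

Let $C,\theta$ work for $k-1$, and let $a\geq b$ be the values of $\Phi_{k-1}$. If $b=0$ then $\Phi_k(xy)\leq A+B$, so assume $b>0$ and put $t=(b/a)^\theta$. For $\lambda\geq1$ we have $\Psi(\lambda r)\leq\lambda^{s+1}\Psi(r)$. Together with (\ref{eq:BCH}) this gives
\[
\Psi(\Phi_{k-1}(xy))\leq(1+Ct)^{s+1}\Psi(a),\qquad
\|P_k(x,y)\|\leq t\Psi(a),
\]
and $t\leq(\Psi(b)/\Psi(a))^{\theta'}$ with $\theta'=\theta/(s+1)$. Since $t\leq1$, $\Psi(a)\leq A$ and $\Psi(b)\leq B$, for some constant $C'$ we get
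\[
\Phi_k(xy)\leq A+B+C't\Psi(a)\leq A+(1+C')A^{1-\theta'}B^{\theta'}.
\]
This proves (\ref{eq:holder}). Take $k=s$ and $\gamma=\min\{\theta,1/C\}$. For $0\leq r\leq1$ we have $1+Cr^\theta\leq1+r^\gamma/\gamma\leq(1+r^\gamma)^{1/\gamma}$, so $\Phi(xy)^\gamma\leq A^\gamma+B^\gamma$.
\end{proof}

To control boundaries we need $y^{-1}x$ to lie inside the ball with room to spare. This holds when $x$ and $y$ first become large in the same layer.

\begin{lem}\label{lem:deep}
Let $1\leq k\leq s$, let $L>0$ and let $H\subseteq N$ be finite. There is an $R$ with the following property. If $x,y$ have the same color and
\[
\Phi_{k-1}(x),\Phi_{k-1}(y)\leq L,\qquad\Phi_k(y)\geq R,\qquad\Phi_k(x)\geq\Phi(y),
\]
then $\Phi(hy^{-1}x)\leq\Phi(x)$ for all $h\in H$.
\end{lem}

\begin{proof}
Note that $\Phi_j(x)\geq\Phi_j(y)\geq R$ for $j\geq k$. Put $v=y^{-1}x$ and $z=hv$. We show that
\begin{equation}\label{eq:deep}
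\Phi_j(z)\leq\Phi_j(x)-\big(\tfrac12-2(j-k)\varepsilon\big)\Phi_j(y),\qquad k\leq j\leq s.
\end{equation}
The coefficient of $\Phi_j(y)$ in parentheses is always at least $\frac14$.

By proposition \ref{prop:conical}, $\Phi_{k-1}(v)\leq L$. Hence $\Phi_{k-1}(z)$ and $\|z_k-v_k\|$ are bounded in terms of $L$ and $H$, and for some $C=C(L,H)$,
\[
\Phi_k(z)\leq\Phi_k(v)+C\leq\Phi_k(x)-\tfrac34\Phi_k(y)+C.
\]
This gives (\ref{eq:deep}) for $j=k$ when $R\geq4C$.

Assume also that $R\geq2\max_H\Phi$. Let $j>k$, and put $a=\Phi_{j-1}(x)$ and $b=\Phi_{j-1}(y)$, so that $a\geq b\geq R$. Since $\Phi_{j-1}(v)\leq a$ and $\Phi(h)\leq b/2$, (\ref{eq:BCH}) gives
\[
\|z_j-v_j\|\leq\Phi(h)+C_0\Phi(h)(1+a)^s\leq C_0b(1+a)^s.
\]
The same bound holds for $\|v_j-(x_j-y_j)\|$. So lemma \ref{lem:step} carries (\ref{eq:deep}) from $j-1$ to $j$.
\end{proof}

\section{Almost orthogonality and the mass of boundaries}\label{sec:boundary}

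We now prove theorem \ref{thm:boundary}. Pull back the colors and the functions $\Phi_k$ to $\Gamma$ by $\rho$. Fix $\sigma$, and for $Q\subseteq\Gamma$ write
\[
\nu_\omega(Q)=\sum_{g\in Q}w_g(\omega),\qquad
\beta_n(Q)(\omega)=\frac{\nu_\omega(Q\cap\partial_\sigma B_n)}{\nu_\omega(B_n)}.
\]
We prove by downward induction on $k$ that
\begin{equation}\label{eq:induction}
\beta_n(\{\Phi_k\leq L\})\to0\quad\text{almost everywhere, for each }L>0.
\end{equation}
The case $k=0$ is the theorem. For $k=s$, note that $\Phi(\sigma g)$ is bounded on $\{\Phi\leq L\}$ and that $\sigma\in\Gamma_n$ for large $n$. So $\partial_\sigma B_n\cap\{\Phi\leq L\}$ is eventually empty.

Suppose (\ref{eq:induction}) holds for $k$ and fails for $k-1$. Then there are $L,\eta>0$, a set $Q\subseteq\{\Phi_{k-1}\leq L\}$ of a single color, and a set $E$ of positive measure on which $\limsup_n\beta_n(Q)>\eta$. By the case $k$, for every $R$,
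\begin{equation}\label{eq:heavy}
\limsup_n\beta_n(Q\cap\{\Phi_k\geq R\})>\eta\qquad\text{almost everywhere on }E.
\end{equation}

\smallskip\noindent\textbf{Choosing the scales.}
We define finite sets $D_j\subseteq Q$ and bounded measurable functions $n_j:\Omega\to\mathbb N$ recursively. At stage $j$ put $D=\bigcup_{i<j}D_i$ and $H_j=\{e\}\cup\sigma D$. Let $R_j$ exceed the values of $\Phi$ on $D$, and also the constant of lemma \ref{lem:deep} for $k,L,\rho(H_j)$.

By (\ref{eq:heavy}) there is an integer $b_j$ such that, on at least half of $E$, some $n\leq b_j$ satisfies
\[
D\cup\{\sigma\}\subseteq\Gamma_n,\qquad\beta_n(Q\cap\{\Phi_k\geq R_j\})(\omega)>\eta.
\]
Let $n_j(\omega)$ be the least such $n$, or $b_j$ if there is none. Put
\[
D_j=B_{b_j}\cap Q\cap\{\Phi_k\geq R_j\},\qquad U_j(\omega)=D_j\cap\partial_\sigma B_{n_j(\omega)}.
\]

\smallskip\noindent\textbf{Pushing the boundary inward.}
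We claim that, for every $l$ and $\omega$,
\begin{equation}\label{eq:disjoint}
\text{the sets }D_j^{-1}U_l(\omega),\ j<l,\text{ are pairwise disjoint subsets of }B_{n_l(\omega)}.
\end{equation}
Let $y\in D_j$ and $x\in U_l(\omega)$. These points satisfy the hypotheses of lemma \ref{lem:deep}, and $H_jy^{-1}x\subseteq\Gamma_{n_l(\omega)}$. Hence
\[
H_jy^{-1}x\subseteq B_{n_l(\omega)}.
\]
As $e\in H_j$, this gives the inclusion in (\ref{eq:disjoint}). Suppose $y^{-1}x=(y')^{-1}x'$ with $x'\in U_l(\omega)$, $y'\in D_i$ and $i<j$. Then $\sigma x'=(\sigma y')y^{-1}x\in B_{n_l(\omega)}$, because $\sigma y'\in H_j$. This contradicts $x'\in\partial_\sigma B_{n_l(\omega)}$.

\smallskip\noindent\textbf{The dual functions.}
Define
\[
q_j(\omega,g)=\frac{1_{U_j(\omega)}(g)}{\nu_\omega(B_{n_j(\omega)})},\qquad
p_j(\omega)=\sum_gq_j(g^{-1}\omega,g).
\]
Then
\begin{equation}\label{eq:substochastic}
\sum_gq_j(\omega,g)w_g(\omega)\leq1,
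\end{equation}
and a change of variables gives
\begin{equation}\label{eq:first}
\int p_j\,d\mu=\int\frac{\nu_\omega(U_j(\omega))}{\nu_\omega(B_{n_j(\omega)})}\,d\mu\geq\delta:=\tfrac12\eta\mu(E).
\end{equation}
Expand $p_l(\omega)p_j(\omega)$ as the sum of the terms $q_l(x^{-1}\omega,x)q_j(y^{-1}\omega,y)$. In the integral of each term replace $\omega$ by $x\omega$, and write $x=yz$. Since $w_{yz}(\omega)=w_y(z\omega)w_z(\omega)$, we obtain
\begin{equation}\label{eq:product}
\int p_lp_j\,d\mu=\int\sum_zw_z(\omega)\sum_yq_l(\omega,yz)\,q_j(z\omega,y)\,w_y(z\omega)\,d\mu.
\end{equation}
By (\ref{eq:substochastic}), the inner sum is at most $1/\nu_\omega(B_{n_l(\omega)})$.

\smallskip\noindent\textbf{Distinct scales.}
A non-zero term in (\ref{eq:product}) has $z\in D_j^{-1}U_l(\omega)$. So by (\ref{eq:disjoint}),
\[
\sum_{j<l}\int p_lp_j\,d\mu\leq\int\sum_{j<l}\frac{\nu_\omega(D_j^{-1}U_l(\omega))}{\nu_\omega(B_{n_l(\omega)})}\,d\mu\leq1.
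\]

\smallskip\noindent\textbf{Equal scales.}
Here we use the symmetrization familiar from the Kolmogorov-Seliverstov-Plessner method. In the expansion of $p_l^2$, at the cost of a factor $2$, keep only the terms with $n_l(y^{-1}\omega)\leq n_l(x^{-1}\omega)$. In (\ref{eq:product}) these are the terms with $n_l(z\omega)\leq n_l(\omega)$. If such a term is non-zero, then $y$ and $yz$ both lie in $Q\cap B_{n_l(\omega)}$, and so $z\in B_{n_l(\omega)}$ by (\ref{eq:closed}). Therefore $\int p_l^2\,d\mu\leq2$.

\smallskip\noindent\textbf{The contradiction.}
Since $\mu$ is a probability measure, (\ref{eq:first}) and the last two estimates give
\[
(J\delta)^2\leq\int\Big(\sum_{j=1}^Jp_j\Big)^2d\mu\leq4J
\]
for every $J$. This is false for large $J$, and theorem \ref{thm:boundary} follows.\hfill\qedsymbol

\section{Proof of the ratio theorem}\label{sec:ratio}

Replacing $\mu$ by an equivalent probability measure $h_0\mu$, and $f,h$ by $f/h_0,h/h_0$, changes neither the ratios nor the integrals. Moreover $R_n(f,h)=R_n(f,1)/R_n(h,1)$. So to show that a sequence is good we may assume $\mu(\Omega)=1$ and $h=1$.

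\subsection*{Proof of theorem \ref{thm:balls}}

We follow the scheme of \cite{B83,F07,H10}, beginning with the maximal inequality. The kernel of $\rho$ meets each $\Gamma_n$ in a finite set and the image is nilpotent, so $\Gamma$ is amenable. Let $f\geq0$ and $t>0$, fix $l$, and let $E=\{\max_{n\leq l}R_n(f,1)>t\}$. For a finite $W\subseteq\Gamma$ put $U_\omega=\{u\in W:u\omega\in E\}$. By the chain rule, each $u\in U_\omega$ has an $n\leq l$ with
\[
t\,\nu_\omega(B_nu)<\sum_{g\in B_nu}\widehat T^gf(\omega).
\]
Lemma \ref{lem:cover} yields $t\nu_\omega(U_\omega)\leq\chi\sum_{g\in B_lW}\widehat T^gf(\omega)$. Integrating, $t|W|\mu(E)\leq\chi|B_lW|\int f$. Letting $W$ run through a F\o lner sequence and then $l\to\infty$, we conclude that for all $f\in L^1$,
\begin{equation}\label{eq:maximal}
\mu\{\sup_n|R_n(f,1)|>t\}\leq\frac\chi t\|f\|_1.
\end{equation}

Let $\mathcal F$ be the space of $f\in L^1$ for which $R_n(f,1)\to\mathbb E(f|\mathcal I)$ almost everywhere. By (\ref{eq:maximal}) it is closed, and it contains the bounded invariant functions. If $f$ and $\widehat T^\sigma f$ are both bounded, then
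\[
S_n(f-\widehat T^\sigma f)=\sum_{g\in\partial_{\sigma^{-1}}B_n}\widehat T^gf-\sum_{g\in\partial_\sigma B_n}\widehat T^g(\widehat T^\sigma f),
\]
which is $o(S_n1)$ by theorem \ref{thm:boundary}. Since $\mathbb E(f-\widehat T^\sigma f|\mathcal I)=0$, this coboundary lies in $\mathcal F$. Such $f$ are dense in $L^1$ by truncation, so $\mathcal F$ contains $f-\widehat T^\sigma f$ for all $f\in L^1$ and $\sigma\in\Gamma$.

A function $\psi\in L^\infty$ annihilating $\mathcal F$ is therefore invariant. It then belongs to $\mathcal F$, and so vanishes. By the Hahn-Banach theorem $\mathcal F=L^1$.\hfill\qedsymbol

\subsection*{Proof of theorem \ref{thm:main}}

Clearly (\ref{it:all}) implies (\ref{it:some}). Proposition \ref{prop:nonamenable} and corollary \ref{cor:growth} show that (\ref{it:some}) implies (\ref{it:growth}). Assume (\ref{it:growth}), with $d$ a positive integer.

\smallskip\noindent\textbf{Finitely generated subgroups.}
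Let $H\leq G$ be finitely generated. By Gromov's theorem \cite{G81} it has a torsion-free nilpotent normal subgroup $M$ of finite index. The Hirsch length of $M$ is at most its growth degree, hence at most $d$. The factors of the upper central series of $M$ are free abelian, of total rank at most $d$, and $H$ acts on their direct sum through the finite group $H/M$. Finite subgroups of $GL_d(\mathbb Z)$ embed in $GL_d(\mathbb Z/3\mathbb Z)$ by Minkowski's lemma, so the kernel $H^0$ of this action has index at most $3^{d^2}$.

By construction $M$ lies in the $d$-th term of the upper central series of $H^0$, which therefore has finite index. By Baer's theorem \cite[14.5.1]{R96}, this implies that the term $\gamma_{d+1}(H^0)$ of the lower central series is finite.

\smallskip\noindent\textbf{A homomorphism to a Lie group.}
Let $H_n$ be finitely generated subgroups increasing to $G$. Along a subsequence, the $H_n^0$ converge pointwise to a subgroup $\Gamma$. Its index is at most $3^{d^2}$, because among any $3^{d^2}+1$ elements of $G$ some pair lies in a common left coset of $H_n^0$ for infinitely many $n$ in this subsequence.

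Every finitely generated $H\leq\Gamma$ lies in some $H_n^0$. So $\gamma_{d+1}(H)$ is finite, and the torsion elements of $H$ form a finite subgroup. Consequently the torsion elements of $\Gamma$ form a normal subgroup $T$, and $\Gamma/T$ is torsion-free and nilpotent of step at most $d$.

The rational Malcev completions of the finitely generated subgroups of $\Gamma/T$ have dimension at most $d$, so their directed union stabilizes. Thus $\Gamma/T$ embeds in the rational points of a simply connected nilpotent Lie group $N$, and its finitely generated subgroups are discrete there (see \cite[Chapter II]{Ra72}). Let $\rho:\Gamma\to N$ be the resulting homomorphism. Take finitely generated subgroups $\Gamma_n$ increasing to $\Gamma$, and $r_n=n$. Since $T\cap\Gamma_n$ is finite and $\Phi$ is proper, the sets $B_n$ of theorem \ref{thm:balls} are finite.

\smallskip\noindent\textbf{Passing to $G$.}
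Let $P$ be a set of representatives for the left cosets of $\Gamma$, and put $F_n=PB_n$. These sets increase to $G$. Consider an ergodic non-singular action of $G$ on a probability space, and let $\mathcal I$ be the $\sigma$-algebra of $\Gamma$-invariant sets. For $f\in L^1$ write $f^P=\sum_{p\in P}\widehat T^pf$. By theorem \ref{thm:balls},
\[
\frac{\sum_{g\in F_n}\widehat T^gf}{\sum_{g\in F_n}\widehat T^g1}
=\frac{\sum_{g\in B_n}\widehat T^gf^P}{\sum_{g\in B_n}\widehat T^g1^P}
\longrightarrow\frac{\mathbb E(f^P|\mathcal I)}{\mathbb E(1^P|\mathcal I)}
\]
almost everywhere, the last denominator being positive. For $A\in\mathcal I$ the function $\sum_{p\in P}1_{pA}$ is $G$-invariant, hence equal to a constant $c_A$. Therefore
\[
\int_Af^Pd\mu=\sum_{p\in P}\int_{pA}f\,d\mu=c_A\int f\,d\mu=\int f\,d\mu\cdot\int_A1^Pd\mu.
\]
The limit above is thus $\int f\,d\mu$, which proves (\ref{it:all}).\hfill\qedsymbol

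\end{document}
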